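\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Dfn}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}

\def\G{\Gamma}
\def\eps{\varepsilon}
\def\bc{{\mathbb C}}
\def\br{{\mathbb R}}
\def\bz{{\mathbb Z}}
\def\bk{{\mathbb K}}
\def\bp{{\mathbb P}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Zeta functions and local limits in higher rank]{Ihara's zeta function and the local limit theorem\\ for lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C25, 60B15; Secondary 11M36, 22E40, 46L54.}
\keywords{Periodic graphs, Ihara zeta function, analytic continuation, local limit theorem, lattices, free cumulants.}

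\begin{abstract}
We show that every lattice in a connected centre-free semisimple Lie group without compact factors, for instance $SL_3(\bz)$, has a Cayley graph whose return probabilities are asymptotic to $c\rho^n n^{-3/2}$. This disproves, in every rank greater than one, the conjecture that a cocompact lattice inherits the local limit exponent of the ambient Lie group. The adjacency operator of the graph has purely absolutely continuous spectrum, filling a single interval. The Ihara zeta function continues across the critical circle as a two-valued function with at most four branch points, and the prime cycles obey a complete asymptotic expansion. The same results hold for finitely generated acylindrically hyperbolic groups without nontrivial finite normal subgroups.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The zeta function of a finite graph, which goes back to Ihara \cite{Ihara} and was put in general form by Bass \cite{Bass}, is an Euler product over prime cycles. It is rational, and for regular graphs it has a functional equation. Clair and Mokhtari-Sharghi \cite{ClMS} extended the Euler product to infinite periodic graphs, and Guido, Isola and Lapidus \cite{GIL} expressed it through an analytic determinant in a von Neumann algebra. For a $(q+1)$-regular graph, their formula defines the zeta function on both sides of the critical circle $|u|=q^{-1/2}$. They note that it is not clear whether the outer function is an analytic continuation of the inner one. Clair studied this question for graphs with a $\bz$-action \cite{Clair1} and for the square grid \cite{Clair2}, where Fourier analysis is available. See \cite{GI,LPS} for later developments.

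For a Cayley graph, the question concerns the regularity of the spectral measure, about which little is known in general; see \cite{Bor}. Even the first singularity of the zeta function is hard to describe. Doing so amounts to the local limit problem, that of finding the asymptotics of the return probabilities $p_n$ of the random walk. On a semisimple Lie group, Bougerol \cite{Bou} obtained asymptotics of the form $c\rho^nn^{-a}$ for absolutely continuous walks, with $a$ depending only on the group. One has $a=3/2$ in rank one, $a\geq3$ in higher rank, and $a=4$ for $SL_3(\br)$. The introduction of \cite{Gou} records the conjecture that random walks on a cocompact lattice have the same exponent $a$. For finitely supported symmetric walks this is true in rank one. Indeed, following work of Lalley \cite{Lal} and of Gou\"ezel and Lalley \cite{GL}, Gou\"ezel \cite{Gou} obtained the exponent $3/2$ on all non-elementary hyperbolic groups. To our knowledge, the asymptotics of $p_n$ were not known for any generating walk of finite support on a lattice in a simple real Lie group of higher rank.

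This paper has two aims: to show that the conjecture fails for every lattice of higher rank, and to continue the zeta function of the graphs which witness the failure.

Concerning the first, let $\G$ be a lattice in a connected semisimple Lie group with trivial centre and no compact factors. We prove (Theorem \ref{thm:main}) that every finite generating set of $\G$ can be enlarged to one whose simple random walk satisfies
$$
p_n=\rho^n n^{-3/2}\Bigl(c_0+\frac{c_1}{n}+\frac{c_2}{n^2}+\cdots\Bigr),\qquad c_0>0,
$$
in the sense of asymptotic expansions. In fact, we describe the whole spectral measure. It has the form $h(\lambda)\sqrt{(\lambda_+-\lambda)(\lambda-\lambda_-)}\,d\lambda$, with $h$ positive and analytic on $[\lambda_-,\lambda_+]$. The theorem also covers finitely generated discrete Zariski dense subgroups, and groups such as mapping class groups and $\mathrm{Out}(F_n)$. The generating sets are large, and we make no claim about the familiar ones.

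Concerning the second, the zeta function turns out to be two-valued near the critical circle (Theorem \ref{thm:zeta}). Continuation straight across the singular set does not give the function defined by the determinant formula, but continuation along a path which crosses it twice does. This answers the question of \cite{GIL} for these graphs.

The closest earlier phenomenon is Cartwright's discovery \cite{Car} that the local limit exponent of a free product of lattices $\bz^r$ may depend on the walk. His proof uses the exact equations which hold in a free product, and a lattice of higher rank has no such splitting. We show instead that the free cumulants of the adjacency operator, in the sense of Voiculescu and Speicher \cite{Sp}, are very small. They are computed by an expansion in the self-intersections of a path, which is a planar relative of the lace expansion of Brydges and Spencer \cite{BS}. The passage from small cumulants to an analytic density follows the superconvergence argument of Bercovici and Voiculescu \cite{BV}. The generators are chosen by ping-pong, in the tradition of Tits \cite{Tits} and of the proofs of $C^*$-simplicity \cite{BCH}. Asymptotic freeness in these groups has recently been used to compute limits of operator norms \cite{AGKP,Vig}. The present problem requires estimates for one fixed generating set, uniform over words of all lengths.

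The plan is the following. Section \ref{sec:prelim} introduces a ping-pong condition on a generating set and derives from it a bound on the number of polygons. Section \ref{sec:cumulants} turns this into a bound on the cumulants. The spectral measure and the local limit theorem are treated in Section \ref{sec:spectral}, and the zeta function in Section \ref{sec:zeta}. In the last section we construct generating sets which satisfy the condition.

\section{Preliminary results}\label{sec:prelim}

Let $\G$ be a group with identity $e$, and let $S\subset\G\setminus\{e\}$ be a finite symmetric set. We write $d=|S|=q+1$. The Cayley graph $X$ has vertex set $\G$, with $x$ adjacent to $sx$ for $s\in S$, and $\G$ acts on it by right translations. Let $A$ be its adjacency operator on $\ell^2(\G)$. We denote by $\nu$ the spectral measure of $A$ at $\delta_e$, and set
$$
G_x(\lambda):=(\lambda-A)^{-1}(x,e),\qquad G:=G_e,\qquad p_n(x):=d^{-n}A^n(x,e).
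$$

\begin{Dfn}[Separated sets]\label{def:sep}
Let $D\geq1$. The set $S$ is \emph{$D$-separated} if there are pairwise disjoint, possibly empty, subsets $U_s\subset\G$, $s\in S$, with the following properties.
\begin{itemize}
\item[$(i)$] For each $x\in\G$, we have $sx\in U_s$ for all but at most $D$ elements $s\in S$.
\item[$(ii)$] For each $w\neq e$ there is $T_w\subset S$, with $|T_w|\leq D$, such that $wU_s\cap U_t=\emptyset$ whenever $s,t\in S\setminus T_w$.
\end{itemize}
\end{Dfn}

\begin{rem}\label{rem:sep}
It is enough to find sets $U_s$ with these properties in some nonempty $\G$-set, since they can be pulled back by an orbit map. Also, if $S_1$ is $D$-separated and $S_0\subset\G\setminus\{e\}$ is finite and symmetric, then $S_0\cup S_1$ is $(D+|S_0|)$-separated: take $U_s=\emptyset$ for $s\in S_0\setminus S_1$.
\end{rem}

\begin{Dfn}[Chains and patterns]
$(i)$ A \emph{chain} is a family $\omega=(\omega_t)_{t\in I}$ of elements of $\G$, indexed by a finite nonempty set $I\subset\bz$. Its \emph{increments} are the elements $\omega_{t'}\omega_t^{-1}$, for $t<t'$ consecutive in $I$. It is \emph{closed} if its first and last terms agree. It is \emph{simple} if no two of its terms agree, except possibly the first and the last. It is a \emph{path} of length $n=|\omega|$ if $I=\{0,\dots,n\}$ and all increments lie in $S$.

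$(ii)$ A \emph{pattern} is a finite word, each letter of which is either an element of $\G$ or a blank. A \emph{filling} replaces each blank by an element of $S$. The filled word $y_1,\dots,y_n$ defines the chain $\omega_0=e$, $\omega_t=y_t\omega_{t-1}$.
\end{Dfn}

The next lemma is the only place where separation is used. It matters that the bound does not depend on the prescribed letters.

\begin{Lemma}\label{lem:polygons}
Let $S$ be $D$-separated, and set $\eps:=6Dd^{-1/6}$. Fix $y\in\G$ and a pattern with $m$ blanks. The number of fillings whose chain is simple and ends at $y$ is at most $(\eps\sqrt d)^m$, unless $y=e$ and the pattern consists of two blanks and nothing else. In that case, which we call a \emph{digon}, the number is $d$.
\end{Lemma}

\begin{proof}
The statement on digons is clear, and we exclude that case. Given a filling, call a blank position $t$ \emph{rising} if $\omega_t\in U_{y_t}$. Call it \emph{falling} if it is not rising and $\omega_{t-1}\in U_{y_t^{-1}}$, and \emph{neutral} otherwise. Since the sets $U_s$ are disjoint, a rising letter is determined by $\omega_t$, and a falling letter by $\omega_{t-1}$. By Definition \ref{def:sep}$(i)$, a neutral letter has at most $D$ possible values if $\omega_{t-1}$ is known, and also if $\omega_t$ is known.

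Fix the type of each blank, in one of $3^m$ ways. Let $m_+$, $m_-$, $m_0$ be the numbers of rising, falling and neutral positions. We estimate the number of fillings of this type in two ways.

First, choose all the rising letters and read the chain forwards from $\omega_0=e$. This gives at most $d^{m_+}D^{m_0}$ fillings. Choosing the falling letters and reading backwards from $\omega_n=y$ gives at most $d^{m_-}D^{m_0}$. Hence there are at most
\begin{equation}\label{eq:first}
D^m d^{(m-m_0)/2}
\end{equation}
fillings.

Second, choose all the neutral letters, in $d^{m_0}$ ways. Suppose that some unknown rising letter precedes some unknown falling letter. Then there are such positions $t<t'$ with all the letters between them known; take the first such pair. We have $\omega_{t'-1}=w\omega_t$ for a known element $w$, so that
$$
wU_{y_t}\cap U_{y_{t'}^{-1}}\neq\emptyset .
$$
If $t'=t+1$, then $w=e$, whence $y_{t+1}=y_t^{-1}$ and $\omega_{t+1}=\omega_{t-1}$. In a simple chain this happens only for the digon. So $1\leq t<t'-1\leq n-1$, and $w\neq e$ by simplicity. By Definition \ref{def:sep}$(ii)$, either $y_t$ or $y_{t'}^{-1}$ lies in $T_w$. We may therefore reveal one more letter at the cost of $2D$ choices.

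Repeat this until all unknown falling letters precede all unknown rising letters. The former are then determined by reading forwards from $e$, and the latter by reading backwards from $y$. So there are at most
\begin{equation}\label{eq:second}
(2D)^m d^{m_0}
\end{equation}
fillings. Since $\min\{m_0,(m-m_0)/2\}\leq m/3$, the estimates \eqref{eq:first} and \eqref{eq:second} give the total bound $(6D)^md^{m/3}=(\eps\sqrt d)^m$.
\end{proof}

\section{The cumulant expansion}\label{sec:cumulants}

In this section we expand the inverse function of $G$ as a signed sum over closed paths, and we show that almost all of this sum cancels.

\begin{Dfn}[Chords]
A \emph{chord} of a chain $\omega=(\omega_t)_{t\in I}$ is a pair $(i,j)$ of indices with $i<j$ and $\omega_i=\omega_j$. Two chords \emph{cross} if they can be written $(i,j)$ and $(a,b)$ with $i<a<j<b$. We set
$$
c(\omega):=\sum_{\mathcal C}(-1)^{|\mathcal C|},
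$$
where $\mathcal C$ runs over the sets of pairwise non-crossing chords which do not contain $(\min I,\max I)$.
\end{Dfn}

For $n\geq1$, let $\kappa_n$ be the sum of $c(\omega)$ over the closed paths of length $n$ starting at $e$. Note that $\kappa_1=0$ and $\kappa_2=d$. Define the formal power series
$$
\kappa(g):=\sum_{n\geq1}\kappa_ng^n,\qquad \Phi_e(g):=1,\qquad
\Phi_x(g):=\sum_{\omega}c(\omega)g^{|\omega|}\quad(x\neq e),
$$
where the last sum is over the paths from $e$ to $x$.

\begin{Prop}\label{prop:formal}
For every $x\in\G$, we have $(1+\kappa(g)-gA)^{-1}(x,e)=\Phi_x(g)$.
\end{Prop}

\begin{proof}
Consider the sum of $(-1)^{|\mathcal C|}g^{|\omega|}$ over all paths $\omega$ from $e$ to $x$ and all non-crossing sets $\mathcal C$ of chords, now allowing the chord $(0,|\omega|)$.

The maximal chords of $\mathcal C$ span intervals with disjoint interiors. They cut $\omega$, in a unique way, into single steps lying under no chord and closed paths lying under a maximal chord. A piece of the first kind contributes $gA$, and one of the second kind contributes $-\kappa(g)$. So the sum is the $(x,e)$ entry of $\sum_{k\geq0}(gA-\kappa(g))^k$.

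If $x\neq e$, the same sum is $\Phi_x(g)$ by definition. If $x=e$, each path of positive length contributes zero, because the chord $(0,|\omega|)$ crosses no other and can be added or removed at will. The sum is then $1$.
\end{proof}

The case $x=e$ says that $g\mapsto(1+\kappa(g))/g$ is the inverse function of $G$. Thus the $\kappa_n$ are the free cumulants of $\nu$.

\begin{Lemma}\label{lem:recursion}
If the chain $\omega=(\omega_t)_{t\in I}$ is simple, then $c(\omega)=1$. Otherwise, let $(i,j)$ be the chord with least $j$. Then
\begin{equation}\label{eq:recursion}
c(\omega)=-\sum_{(a,b)}c(\omega|_{I'})\,c(\omega|_{I''}),
\end{equation}
where $(a,b)$ runs over the chords with $i<a<j<b$, and
$$
I':=\{t\in I: a\leq t\leq b\},\qquad I'':=\{t\in I: t\leq i\text{ or }t\geq b\}.
$$
\end{Lemma}

\begin{proof}
The first claim is clear. Suppose that $\omega$ is not simple. The terms of $\omega$ before time $j$ are distinct, so $i$ is unique and $(i,j)\neq(\min I,\max I)$. The sets $\mathcal C$ in which no chord crosses $(i,j)$ cancel in pairs, by adding or removing $(i,j)$.

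Since no chord ends before $j$, a chord $(a,b)$ which crosses $(i,j)$ satisfies $i<a<j<b$. The chords of this kind in a non-crossing set are nested. Consider the sets $\mathcal C$ for which a given $(a,b)$ is the outermost one.

The other chords of $\mathcal C$ inside $[a,b]$ form an arbitrary set of the kind counted by $c(\omega|_{I'})$. Each remaining chord has no endpoint strictly between $a$ and $b$. If it had an endpoint $t$ with $i<t\leq a$, its other endpoint would be at least $j$, hence at least $b$. It would then cross $(i,j)$ and enclose $(a,b)$, which is excluded. So the remaining chords have their endpoints in $I''$. Conversely, a chord with endpoints in $I''$ crosses neither $(i,j)$ nor any chord inside $[a,b]$. Hence the remaining chords form an arbitrary set of the kind counted by $c(\omega|_{I''})$. The chord $(a,b)$ itself supplies the minus sign.
\end{proof}

\begin{Thm}[Cumulant bound]\label{thm:cumulants}
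Let $S$ be $D$-separated, assume that $\eps=6Dd^{-1/6}\leq1$, and set $\eta:=48\,\eps^{1/3}$. For $n\geq1$ and $x\in\G$, with $(n,x)\neq(2,e)$, we have
$$
\sum_\omega|c(\omega)|\leq(\eta\sqrt d)^n,
$$
where the sum is over the paths of length $n$ from $e$ to $x$. In particular, $|\kappa_n|\leq(\eta\sqrt d)^n$ for $n\geq3$.
\end{Thm}

\begin{proof}
Apply \eqref{eq:recursion} to $\omega$, then to both factors of each term, and so on until only simple chains remain. This writes $c(\omega)$ as a sum of terms $\pm1$. Each term corresponds to a binary tree of index sets, which we call a \emph{history}. The root is $\{0,\dots,n\}$. An internal node $I$ carries a quadruple $i<a<j<b$, and has an \emph{inner} child $I'$ and an \emph{outer} child $I''$. The restriction of $\omega$ to each leaf is simple. We shall bound the number of histories, and then the number of paths with a given history.

\smallskip
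\emph{Step 1: the shape of a history.} Define the \emph{head} of the root to be $\{0\}$. Define the heads of the children of $I$ to be
$$
\{t\in I:a\leq t\leq j\}\subset I',\qquad \{t\in I:t\leq i\}\cup\{b\}\subset I''.
$$
The path $\omega$ is injective on each head. This follows from the minimality of $j$, together with $\omega_j=\omega_i$ and $\omega_b=\omega_a$. Hence the time $j$ of any internal node comes after its head. By induction, the elements of a node, from the last element of its head onwards, are consecutive integers.

The chain on an inner child is closed, and an outer child has the same first and last index as its parent. So all the descendants of an inner child carry closed chains. At an internal node $I$ with a closed chain we have
\begin{equation}\label{eq:last}
b<\max I,
\end{equation}
because $\omega_b=\omega_a\neq\omega_{\min I}$.

Let a node have quadruple $(i,a,j,b)$, and let $(i_1,a_1,j_1,b_1)$ be a quadruple further down the tree. The preceding remarks give the following alternative.
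\begin{itemize}
\item If it lies on the inner side, then $a\leq i_1$ and $j<j_1<b_1<b$.
\item If it lies on the outer side, then $b<j_1$, and none of its entries lies strictly between $i$ and $b$.
\end{itemize}
Consequently, the times $j$ and $b$ of all the internal nodes are distinct. Moreover, within each of the three families of pairs $\{(j,b)\}$, $\{(a,b)\}$ and $\{(i,b)\}$, no two pairs cross.

\smallskip
\emph{Step 2: the number of histories.} A non-crossing family of pairs with distinct right endpoints is determined by the set of right endpoints and the multiset of left endpoints. Indeed, go through the right endpoints in increasing order, and match each with the largest unused left endpoint below it.

So the pairs $(j,b)$ are determined by marking each of $1,\dots,n$ as a $j$, a $b$, or neither. The multiset of the $a$'s can be chosen in at most $\binom{2n}{n}\leq4^n$ ways, and so can that of the $i$'s. These data determine the quadruples. The quadruples determine the history, since in each subtree the top node has the least $j$. Hence there are at most $48^n$ histories.

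\smallskip
\emph{Step 3: the number of paths with a given history.} We reveal the steps of $\omega$ in groups, going down the tree. At an internal node $I$, we reveal the unknown increments of the chain $\omega|_{I\cap[i,j]}$, which is simple and closed. At a leaf, we reveal all the unknown increments of its chain. That chain is simple, and it is either closed or runs from $e$ to $x$.

After an internal node has been treated, the increments in the head of its inner child are known. So is the new increment
$$
\omega_b\omega_i^{-1}=\omega_a\omega_i^{-1}
$$
of its outer child. By induction, when we reach a node, its known increments lie in its head and its unknown increments are steps of the original path. Each step is revealed exactly once.

After a right translation, Lemma \ref{lem:polygons} applies to each group, with the known increments as prescribed letters. So a group of $m$ steps can be chosen in at most $(\eps\sqrt d)^m$ ways, except for a digon, which has two steps and $d$ choices. If $k_0$ groups are digons, the number of paths is at most
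\begin{equation}\label{eq:paths}
d^{k_0}(\eps\sqrt d)^{n-2k_0}=d^{n/2}\eps^{n-2k_0}.
\end{equation}

It remains to bound $k_0$. Every node other than the root has a known increment, and the case $(n,x)=(2,e)$ is excluded. So no leaf gives a digon, and $k_0\leq k$, where $k$ is the number of internal nodes.

For each internal node, the step from $b-1$ to $b$ is the last increment of the inner child. It is unknown there, because $b>j$. By \eqref{eq:last}, it passes unrevealed through the successive outer children, and is finally revealed at a leaf. As the times $b$ are distinct, at least $k$ steps are revealed at leaves. Therefore
$$
3k_0\leq 2k_0+k\leq n,
$$
and \eqref{eq:paths} is at most $d^{n/2}\eps^{n/3}$. Multiplying by $48^n$ completes the proof.
\end{proof}

\section{The spectral measure}\label{sec:spectral}

\begin{Dfn}
The set $S$ is \emph{admissible} if it generates $\G$ and is $D$-separated for some $D$ with $d\geq C_0D^6$. Here $C_0$ is a large absolute constant, to be fixed in the next proof.
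\end{Dfn}

For an admissible set, $\eta\leq48\cdot6^{1/3}C_0^{-1/18}$ is as small as we please. In particular, the series $\kappa$ and $\Phi_x$ converge on a neighbourhood of the disc $|g|\leq4/\sqrt d$. We write $\mathcal D:=\{\lambda\in\bc:|\lambda|<\frac{11}{4}\sqrt d\}$.

\begin{Thm}[Green function]\label{thm:green}
Let $S$ be admissible. There are real numbers $\lambda_-<0<\lambda_+$ in $\mathcal D$ with the following properties. Let $R(\lambda):=\sqrt{(\lambda-\lambda_-)(\lambda-\lambda_+)}$, taking the branch on $\bc\setminus[\lambda_-,\lambda_+]$ which is asymptotic to $\lambda$.
\begin{itemize}
\item[$(i)$] The function $G$ is holomorphic on $\bc\setminus[\lambda_-,\lambda_+]$. There it satisfies $|G|<4/\sqrt d$ and $G_x=G\,\Phi_x(G)$.
\item[$(ii)$] If $F$ is holomorphic for $|g|<4/\sqrt d$, then $F\circ G=F_1+F_2R$ on $\mathcal D\setminus[\lambda_-,\lambda_+]$, with $F_1$ and $F_2$ holomorphic on $\mathcal D$. For $F(g)=g$, the function $F_2$ has no zeros.
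\item[$(iii)$] The spectrum of $A$ is $[\lambda_-,\lambda_+]$ and is purely absolutely continuous. Moreover,
$$
d\nu(\lambda)=h(\lambda)\sqrt{(\lambda_+-\lambda)(\lambda-\lambda_-)}\,d\lambda,
$$
where $h$ is holomorphic on $\mathcal D$ and positive on $[\lambda_-,\lambda_+]$.
\end{itemize}
\end{Thm}

\begin{proof}
By Proposition \ref{prop:formal}, if $g\neq0$ is small and $\lambda g=1+\kappa(g)$, then $G_x(\lambda)=g\Phi_x(g)$. With $\lambda=\zeta\sqrt d$ and $g=w/\sqrt d$, this equation becomes
\begin{equation}\label{eq:quadratic}
w^2-\zeta w+1+\theta(w)=0,\qquad \theta(w):=\sum_{n\geq3}\kappa_nd^{-n/2}w^n .
\end{equation}
The series $\theta$ has real coefficients, and $|\theta(w)|\leq\sum_{n\geq3}(4\eta)^n$ for $|w|\leq4$, by Theorem \ref{thm:cumulants}. Below, $o(1)$ denotes a quantity which tends to zero with $\eta$, uniformly in all other data.

If $|\zeta|\geq5/2$ and $|w|=3/4$, then $|\zeta w|-|w^2+1|\geq5/16$. By Rouch\'e's theorem, \eqref{eq:quadratic} has exactly one root with $|w|<3/4$. This root is holomorphic in $\zeta$ and tends to $0$ at infinity, so for large $\zeta$ it equals $\sqrt d\,G(\lambda)$.

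If $|\zeta|<3$ and $|w|=4$, then $|w^2-\zeta w+1|\geq3$. So \eqref{eq:quadratic} has exactly two roots $w_1,w_2$ with $|w|<4$, counted with multiplicity. Their power sums are given by integrals over $|w|=4$. Hence
$$
\sigma(\zeta):=w_1+w_2=\zeta+o(1),\qquad (w_1-w_2)^2=\zeta^2-4+o(1)
$$
are holomorphic for $|\zeta|<3$, and real for real $\zeta$. In the disc $|\zeta|<11/4$, the second function has exactly two zeros $\zeta_\pm=\pm2+o(1)$. They are simple, and real by symmetry. So this function can be written as $b(\zeta)^2(\zeta-\zeta_-)(\zeta-\zeta_+)$, where $b$ is holomorphic and real on the real axis. By the maximum principle, we can take $b=1+o(1)$. Thus
$$
w_1(\zeta):=\tfrac12\Bigl(\sigma(\zeta)-b(\zeta)\sqrt{(\zeta-\zeta_-)(\zeta-\zeta_+)}\Bigr)
$$
is a holomorphic root of \eqref{eq:quadratic} on this disc slit along $[\zeta_-,\zeta_+]$.

For $5/2<|\zeta|<11/4$, the root $w_1$ is within $o(1)$ of $\frac12(\zeta-\sqrt{\zeta^2-4})$, whose modulus is at most $1/2$. So it coincides with the root found first. We fix $C_0$ large enough for all these assertions to hold, and set $\lambda_\pm:=\zeta_\pm\sqrt d$.

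$(i)$ The two roots glue to a holomorphic function off $[\zeta_-,\zeta_+]$, of modulus less than $4$. The claim follows from the identity theorem.

$(ii)$ Regard $F$ as a function of $w$. Then $F(w_1)+F(w_2)$ and $(F(w_1)-F(w_2))/(w_1-w_2)$ are single-valued and holomorphic away from $\zeta_\pm$, and bounded near these two points. Hence they are holomorphic on the whole disc, which gives the decomposition. For $F(g)=g$ we find $F_2=-b/(2d)$.

$(iii)$ By $(ii)$, the function $G$ extends continuously to each side of $[\lambda_-,\lambda_+]$. Stieltjes inversion gives the formula for $\nu$, with $h=b/(2\pi d)$. All the basis vectors $\delta_x$ have spectral measure $\nu$, and the statement on $A$ follows.
\end{proof}

\begin{Thm}[Local limit theorem]\label{thm:llt}
Let $S$ be admissible and let $X$ be non-bipartite. Then $|\lambda_-|<\lambda_+$. With $\rho:=\lambda_+/d$, for each $x\in\G$ there is an asymptotic expansion
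$$
p_n(x)\sim\rho^nn^{-3/2}\sum_{k\geq0}c_k(x)n^{-k},\qquad c_0(x)>0 .
$$
\end{Thm}

\begin{proof}
Let $m$ be the length of some closed path of odd length. The symmetric operator $A^m-1$ has nonnegative entries, so its norm is the top of its spectrum. This gives $|\lambda_-|^m+1\leq\lambda_+^m-1$, which proves the first claim.

Apply Theorem \ref{thm:green}$(ii)$ to $F(g)=g\Phi_x(g)$. By Stieltjes inversion,
$$
A^n(x,e)=\int_{\lambda_-}^{\lambda_+}\lambda^n\,h_x(\lambda)\sqrt{(\lambda_+-\lambda)(\lambda-\lambda_-)}\,d\lambda,
$$
with $h_x$ holomorphic on $\mathcal D$ and $h_e=h$. Up to an exponentially smaller term, only a neighbourhood of $\lambda_+$ contributes. There we substitute $\lambda=\lambda_+\exp(-t)$, and Watson's lemma gives the expansion. We have $c_0(e)>0$ because $h(\lambda_+)>0$. Finally, $A^{n+l}(x,e)\geq A^n(e,e)$ for $l=\dist(e,x)$, so that $c_0(x)>0$.
\end{proof}

\section{Analytic continuation and the functional equation}\label{sec:zeta}

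Throughout this section $S$ is admissible and contains no element of order two, and $X$ is not bipartite. Then $\G$ acts on $X$ freely and without inversions, and $\chi:=1-d/2$ is an integer. Since $X$ is not a tree, Kesten's theorem \cite{Kes} gives $\lambda_+>2\sqrt q$.

A prime cycle is a primitive closed path without backtracking or tail, taken up to a shift of its origin. Let $\pi(m)$ be the number of $\G$-classes of prime cycles $C$ of length $m$, each counted with weight $1/|\G_C|$, where $\G_C$ is the stabilizer. The zeta function is
$$
Z(u):=\prod_{m\geq1}(1-u^m)^{-\pi(m)},\qquad |u|<1/q .
$$
The determinant formula \cite{ClMS}, \cite[Theorem 4.1]{GIL} states that, for small $u$,
\begin{equation}\label{eq:det}
Z(u)=(1-u^2)^{\chi}\exp\Bigl(-\int\log(1-ut+qu^2)\,d\nu(t)\Bigr).
\end{equation}
Set
$$
\lambda(u):=u^{-1}+qu,\qquad \Sigma:=\{u:\lambda(u)\in[\lambda_-,\lambda_+]\},\qquad W:=\{u:\lambda(u)\in\mathcal D\}.
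$$
The set $\Sigma$ is contained in the union of the critical circle $|u|=q^{-1/2}$ and the real axis. The set $W$ is a connected neighbourhood of $\Sigma$ and of the critical circle, and it does not contain $\pm1$.

For $u\notin\Sigma$, the values $1-ut+qu^2$, $t\in[\lambda_-,\lambda_+]$, fill a segment which avoids $0$. So \eqref{eq:det}, with any branch of the logarithm on that segment, defines a meromorphic function on $\bc\setminus\Sigma$. This is the extension considered in \cite[Section 5]{GIL}, and we still denote it by $Z$.

\begin{Thm}[Continuation of the zeta function]\label{thm:zeta}
Let
$$
F(g):=g\exp\Bigl(-\sum_{n\geq2}\frac{n-1}{n}\,\kappa_ng^n\Bigr).
$$
\begin{itemize}
\item[$(i)$] For $u\notin\Sigma\cup\{0,\pm1\}$, we have
$$
\xi(u):=u(1-u^2)^{-\chi}Z(u)=F\bigl(G(\lambda(u))\bigr).
$$
In particular, $\xi(u)=\xi(1/(qu))$.
\item[$(ii)$] There are holomorphic functions $Z_1$ and $Z_2\not\equiv0$ on $W$ such that
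$$
Z(u)=Z_1(u)+Z_2(u)\,R(\lambda(u)),\qquad u\in W\setminus\Sigma .
$$
Thus $Z$ continues along every path in $W$ which avoids the at most four solutions of $\lambda(u)=\lambda_\pm$, and the continuation is two-valued.
\item[$(iii)$] Continuing $Z$ across an arc of $\Sigma$ gives a function different from \eqref{eq:det}. Nevertheless, the function defined by \eqref{eq:det} outside the critical circle is an analytic continuation of the Euler product.
\end{itemize}
\end{Thm}

\begin{proof}
$(i)$ Along the curve $\lambda=(1+\kappa(g))/g$ we have
$$
\frac{F'(g)}{F(g)}=\frac1g-\sum_{n\geq2}(n-1)\kappa_ng^{n-1}=-g\,\frac{d\lambda}{dg}.
$$
Hence the logarithmic derivative of $F\circ G$ is $-G$. Also $\lambda F(G(\lambda))\to1$ at infinity. It follows that
$$
F(G(\lambda))=\exp\Bigl(-\int\log(\lambda-t)\,d\nu(t)\Bigr)
$$
off $[\lambda_-,\lambda_+]$. Now use $1-ut+qu^2=u(\lambda(u)-t)$ and $\lambda(1/(qu))=\lambda(u)$.

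$(ii)$ The decomposition follows from $(i)$ and Theorem \ref{thm:green}$(ii)$. If $Z_2$ vanished identically, then $\xi'/\xi=-\lambda'(u)G(\lambda(u))$ would have no jump across $\Sigma$. This contradicts Theorem \ref{thm:green}$(iii)$.

$(iii)$ The function $R(\lambda(u))$ changes sign across each arc of $\Sigma$. So one crossing leads from $Z$ to the other branch $Z_1-Z_2R$, and a second crossing leads back. Since $\lambda_+>2\sqrt q$, the set $\Sigma$ contains an arc of the critical circle through $q^{-1/2}$, and also a real segment through that point. Start inside the circle, cross the arc, and then cross the part of the segment which lies outside the circle. The result is the function \eqref{eq:det}.
\end{proof}

\begin{Thm}[Prime cycles]\label{thm:primes}
Let $\beta$ be the larger root of $z^2-\lambda_+z+q=0$. There is an asymptotic expansion
$$
\pi(m)\sim\beta^m m^{-5/2}\sum_{k\geq0}b_km^{-k},\qquad b_0>0 .
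$$
\end{Thm}

\begin{proof}
Let $\alpha(t)$ and $\alpha'(t)$ be the roots of $z^2-tz+q$, with $|\alpha|\geq|\alpha'|$. Comparing the coefficients of $\log Z$ in the Euler product and in \eqref{eq:det}, we get
$$
N_m:=\sum_{l\mid m}l\,\pi(l)=\int\bigl(\alpha(t)^m+\alpha'(t)^m\bigr)\,d\nu(t)-\chi\bigl(1+(-1)^m\bigr).
$$
We know that $|\lambda_-|<\lambda_+$ and $\lambda_+>2\sqrt q$. So $|\alpha|$ attains its maximum $\beta>\sqrt q$ on $[\lambda_-,\lambda_+]$ only at $\lambda_+$, where $\alpha$ is analytic with positive derivative. Theorem \ref{thm:green}$(iii)$ and Watson's lemma expand $N_m$ as $\beta^mm^{-3/2}$ times a series in $1/m$ with positive constant term. Since $0\leq l\pi(l)\leq N_l=O(\beta^l)$, we have $m\pi(m)=N_m+O(\beta^{m/2})$.
\end{proof}

\section{Admissible generating sets in lattices and other groups}\label{sec:groups}

We now construct arbitrarily large $D$-separated sets with $D$ fixed. The delicate point is that Definition \ref{def:sep}$(ii)$ must hold for all $w\neq e$ at once. For linear groups this will follow from discreteness and a compactness argument.

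\begin{Prop}\label{prop:linear}
Let $\bk$ be a local field, let $V=\bk^r$ with $r\geq2$, and let $\G$ be a discrete subgroup of $PGL(V)$. Assume that
\begin{itemize}
\item[$(a)$] every subgroup of finite index in $\G$ acts irreducibly on $V$;
\item[$(b)$] there is a sequence $h_L\in\G$ such that $h_L$ and $h_L^{-1}$ both converge in $\bp(\End V)$ to maps of rank one.
\end{itemize}
Then, for every $k$, the group $\G$ contains a $3r^2$-separated set of $2k$ elements, none of which has order two.
\end{Prop}

\begin{proof}
Write the limit of $h_L^{\pm1}$ as $v\mapsto f^\pm(v)a^\pm$, with $a^\pm\in V$ and $f^\pm\in V^*$. Let $\G^0$ be the identity component of $\G$ in the Zariski topology. It has finite index and is an irreducible topological space. By $(a)$, it follows that
\begin{itemize}
\item[$(*)$] no $\G^0$-orbit in $\bp(V)$ or $\bp(V^*)$ lies in a finite union of proper subspaces.
\end{itemize}
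Given $\gamma_1,\dots,\gamma_{2k}\in\G^0$ and $1\leq i\leq k$, set
$$
s_i:=\gamma_ih_L\gamma_{k+i}^{-1},\qquad s_{k+i}:=s_i^{-1},
$$
and, up to scalars,
$$
a_i:=\gamma_ia^+,\quad a_{k+i}:=\gamma_{k+i}a^-,\quad
f_i:=f^+\circ\gamma_{k+i}^{-1},\quad f_{k+i}:=f^-\circ\gamma_i^{-1}.
$$
For every $i\leq 2k$, the element $s_i$ tends to the map $v\mapsto f_i(v)a_i$ as $L\to\infty$. Different vectors $a_i$ depend on different $\gamma$'s, and so do different forms $f_i$.

\smallskip
\emph{Step 1: general position.} We claim that the $\gamma_i$ can be chosen so that the following conditions hold, for all $M\in\End V$.
\begin{enumerate}
\item The points $[a_i]$ are distinct, and any $r$ of the forms $f_i$ are linearly independent.
\item If $Ma_i\wedge a_i=0$ for $r^2$ indices $i$, then $M$ is a scalar.
\item If $Ma_i\wedge a_j=0$ for $r^2$ pairwise disjoint pairs $(i,j)$ with $i\neq j$, then $M=0$.
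\end{enumerate}
For fixed indices, each condition says that some linear system has the largest possible rank. So it defines a Zariski open subset of the irreducible space $(\G^0)^{2k}$. There are finitely many such subsets, and it suffices to show that each is nonempty.

For (1), choose the $\gamma$'s one at a time, using $(*)$. For (2), suppose that a nonscalar $M$ solves the equations imposed so far. By $(*)$, we can choose the next $a_i$ outside the eigenspaces of $M$, which lowers the dimension of the space of solutions. For (3), suppose that $M\neq0$ solves the equations imposed so far. Choose $a_i$ outside $\ker M$, and then $a_j$ outside the line through $Ma_i$. Again the dimension drops. In both cases $r^2$ steps suffice, and the claim follows.

Say that a set $T$ of indices \emph{covers} a set of pairs if each pair has at least one entry in $T$. For nonscalar $M$, the set of pairs $(i,j)$ with $Ma_i\wedge a_j=0$ is covered by at most $3r^2$ indices. Indeed, take all $i$ with $Ma_i\wedge a_i=0$, together with the entries of a maximal disjoint family of such pairs with $i\neq j$.

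\smallskip
\emph{Step 2: the sets $U_i$.} Let $U_i$ be the open ball of radius $\tau$ about $[a_i]$ in $\bp(V)$. These balls are disjoint for small $\tau$. We claim that, for small $\tau$ and every $w\in\G\setminus\{e\}$, the set
$$
\{(i,j):wU_i\cap U_j\neq\emptyset\}
$$
is covered by at most $3r^2$ indices.

Suppose not. Then there are radii $\tau_n\to0$ and elements $w_n\neq e$ for which this set has no such cover. Passing to a subsequence, we may assume that the set is a fixed one, $\mathcal I$, and that $w_n\to[M]$ in the compact space $\bp(\End V)$. As $\G$ is discrete, $M$ is not a scalar. The relation $Mv\wedge v'=0$ is closed in $\bp(\End V)\times\bp(V)\times\bp(V)$. Hence $Ma_i\wedge a_j=0$ for all $(i,j)\in\mathcal I$, which contradicts Step 1.

This proves property $(ii)$ of Definition \ref{def:sep}. Note that $\tau$ does not depend on $L$.

\smallskip
\emph{Step 3: the choice of $L$.} Any $r$ of the hyperplanes $\ker f_i$ have empty intersection in $\bp(V)$. By compactness, they have open neighbourhoods $O_i$ with the same property. For large $L$, the element $s_i$ maps the compact set $\bp(V)\setminus O_i$ into $U_i$. This gives property $(i)$, with at most $r-1$ exceptions.

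For large $L$ the elements $s_1,\dots,s_{2k}$ are also distinct, because their limits are. In particular $s_i\neq s_i^{-1}$. We conclude by Remark \ref{rem:sep}.
\end{proof}

\begin{Prop}\label{prop:acyl}
Let $\G$ be an acylindrically hyperbolic group without nontrivial finite normal subgroups. For every $k$, it contains a $4$-separated set of $2k$ elements of infinite order.
\end{Prop}

\begin{proof}
We use the following fact, from \cite[Section 6]{DGO} and \cite[Section 5]{Hull}. The group $\G$ acts on a geodesic $\delta$-hyperbolic space $Y$, with base point $o$, and contains pairwise non-commensurable loxodromic elements $h_1,\dots,h_k$ whose axes are geometrically separated. This means that, for each $K$, the sets
$$
\{y\in\langle h_j\rangle o:\dist(y,w\langle h_i\rangle o)\leq K\},\qquad w\in\G,
$$
have uniformly bounded diameter, except when $i=j$ and $w\in\langle h_i\rangle$.

Write $(y|z)$ for the Gromov product at $o$. We take $\delta$ such that $(x|z)\geq\min\{(x|y),(y|z)\}-\delta$. Let $S_1:=\{h_i^{\pm L}:i\leq k\}$. There is $B$, independent of $L$, such that $(so|to)\leq B$ for distinct $s,t\in S_1$. Set
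$$
\ell:=\tfrac12\min_{s\in S_1}\dist(o,so),\qquad U_s:=\{y\in Y:(y|so)\geq\ell\}.
$$
For large $L$ these sets are disjoint. Since $(sy|so)+(y|s^{-1}o)=\dist(o,so)$, we have $sy\in U_s$ unless $y\in U_{s^{-1}}$. This gives property $(i)$.

Let $w\neq e$. At most one $t\in S_1$ has $(wo|to)>B+\delta$, and at most one $s\in S_1$ has $(w^{-1}o|so)>B+\delta$. Moreover, $w$ belongs to at most one subgroup $\langle h_i\rangle$. Let $T_w$ consist of this $t$, this $s$, and the corresponding $h_i^{\pm L}$, insofar as they exist.

Suppose that $s,t\notin T_w$, that $y\in U_s$, and that $wy\in U_t$. For large $L$, hyperbolicity gives $(wo|wy)\leq B+2\delta$ and $(w^{-1}o|y)\leq B+2\delta$. The sum of these two products is $\dist(o,wo)$, which is therefore at most $2B+4\delta$. Hence
$$
(wso|to)\geq\min\{(wso|wy),(wy|to)\}-\delta\geq\ell-2B-5\delta .
$$
So the geodesics $w[o,so]$ and $[o,to]$ stay within a distance independent of $L$ and $w$, along a length which tends to infinity with $L$. For large $L$, geometric separation forces $w\in\langle h_i\rangle$ and $s,t\in\{h_i^{\pm L}\}$ for some $i$. This contradicts the choice of $T_w$.
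\end{proof}

\begin{Thm}[Main theorem]\label{thm:main}
Let $\G$ be a finitely generated group of one of the following kinds:
\begin{itemize}
\item[$(i)$] a lattice, or more generally a discrete Zariski dense subgroup, in a nontrivial connected semisimple real Lie group with trivial centre and no compact factors;
\item[$(ii)$] a cocompact lattice in $PGL_r(\bk)$, where $\bk$ is a local field and $r\geq2$;
\item[$(iii)$] an acylindrically hyperbolic group without nontrivial finite normal subgroups.
\end{itemize}
Every finite symmetric generating set $S_0\subset\G\setminus\{e\}$ is contained in an admissible set $S$ with non-bipartite Cayley graph, such that $S\setminus S_0$ has no element of order two.

Consequently, this Cayley graph satisfies Theorems \ref{thm:green} and \ref{thm:llt}. If $S_0$ has no element of order two, it also satisfies Theorems \ref{thm:zeta} and \ref{thm:primes}.
\end{Thm}

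\begin{proof}
We first check the hypotheses of Proposition \ref{prop:linear} in cases $(i)$ and $(ii)$.

In case $(i)$, lattices are Zariski dense by Borel's density theorem. Let $H$ be the Lie group, and let $\mathfrak n$ be the Lie algebra of the unipotent radical of a minimal parabolic subgroup. Let $V$ be the span of the $H$-orbit of the line $\bigwedge^{\dim\mathfrak n}\mathfrak n$ in $\bigwedge^{\dim\mathfrak n}\mathfrak h$. This representation is irreducible, and loxodromic elements are proximal in it; see \cite[Chapter 6]{BQ}. The orbit of the line is the full flag manifold, on which $H$ acts faithfully. So $H$ embeds as a closed subgroup of $PGL(V)$, and $\G$ is discrete there. Subgroups of finite index in $\G$ are Zariski dense, which gives $(a)$. By \cite{Pra}, the group $\G$ contains a loxodromic element $h$. Its inverse is loxodromic too, so $h_L=h^L$ satisfies $(b)$.

In case $(ii)$, take $V=\bk^r$. A lattice fixes no proper nonzero subspace, since Grassmannians carry no $PGL(V)$-invariant probability measure. This gives $(a)$. Let $z$ be a diagonal matrix whose entries have distinct absolute values. By cocompactness there are $h_L=c_Lz^L\in\G$ with $c_L$ in a compact set, and a subsequence satisfies $(b)$.

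By Propositions \ref{prop:linear} and \ref{prop:acyl}, in all three cases there is $D_1$ such that $\G$ contains arbitrarily large $D_1$-separated sets $S_1$ without elements of order two. Choose $s\in\G$ of infinite order; in case $(ii)$ it exists by Schur's theorem on torsion linear groups. Set
$$
S:=S_0\cup\{s^{\pm1},s^{\pm2}\}\cup S_1 .
$$
The Cayley graph contains a triangle. By Remark \ref{rem:sep}, the set $S$ is $D$-separated with $D=D_1+|S_0|+4$. So it is admissible as soon as $|S_1|\geq C_0D^6$.
\end{proof}

\begin{Cor}
Let $H$ be a connected semisimple real Lie group with finite centre, no compact factors and real rank at least two. Every lattice in $H$ carries a finitely supported, symmetric, generating probability measure whose return probabilities are asymptotic to $c\rho^nn^{-3/2}$, with $c>0$. In particular, the exponent differs from Bougerol's exponent for $H$.
\end{Cor}

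\begin{proof}
Lattices in $H$ are finitely generated. Apply Theorem \ref{thm:main} to the image of the lattice in the adjoint group, and take the uniform measure on the full preimage of $S$. For $n\geq1$, this divides the return probability by the order of the kernel.
\end{proof}

\begin{rem}
Some cocompact lattices in $PGL_3$ over a local field act simply transitively on the vertices of the building \cite{CMSZ}. The $1$-skeleton of the building is then a Cayley graph, and its return probabilities are asymptotic to $c\rho^nn^{-4}$ \cite{CW}. By Theorem \ref{thm:main}$(ii)$, the same group has another Cayley graph with exponent $3/2$. So the local limit exponent, and with it the type of the first singularity of the zeta function, can depend on the generating set even for a group with property (T).
\end{rem}

\end{document}
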